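# On the spectral gap of the polymer pinning dynamics in the localized phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the corner-flip dynamics of a lattice path of length $L$ that receives a weight $\lambda$ at each visit to zero, with or without a hard wall. In the localized phase $\lambda>\lambda_c$, Caputo, Martinelli and Toninelli placed the spectral gap $\gamma_L$ between $cL^{-2}$ and $CL^{-1}$, and conjectured that $L^{-1}$ is the true order. We prove this conjecture and identify the constant:
$$\lim_{L\to\infty}L\gamma_L=\tfrac12\arcsin^2(1-\lambda_c/\lambda).$$
The slowest mode concentrates on a single macroscopic excursion, whose shape is an arc of a cosine. We also prove that local observables relax like $\exp(-c\sqrt t)$, uniformly in $L$. This raises the known exponent from $1/3$ to the optimal value $1/2$.

## 1. Introduction

A random walk that is rewarded for touching a line is the basic model of polymer adsorption and of wetting [8]. When the reward $\lambda$ exceeds a critical value $\lambda_c$, the walk is localized: its excursions have exponential tails, and its correlations decay exponentially in space. Relaxation in time is nevertheless slow, since a long excursion, once present, takes a long time to disappear.

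The same mechanism is expected to govern the low-temperature planar Ising model, with droplets in place of excursions. There Huse and Fisher [9] predicted autocorrelations of order $\exp(-c\sqrt t)$, and Bodineau and Martinelli [1] showed that the gap is at most $L^{-1}$ up to logarithms. See [7] for recent progress on the mixing time.

Without wall or reward, the dynamics of the path is the symmetric exclusion process, whose gap is $1-\cos(\pi/L)$; see [15]. The pinned dynamics was analyzed by Caputo, Martinelli and Toninelli [3]. For the localized phase they proved the following.

**Theorem 1** ([3]). *Let $\lambda>\lambda_c$. Then $cL^{-2}\le\gamma_L\le CL^{-1}$. In infinite volume, $\operatorname{Var}(P_tf)\le C_f\exp(-ct^{1/3})$ for every bounded local $f$, while $\operatorname{Var}(P_tf)\ge c_f\exp(-C\sqrt t)$ for suitable local indicator functions.*

They conjectured that the gap has order $L^{-1}$. Later work treated the delocalized phase [2, 16], the scaling limit for $\lambda=\infty$ [11], and metastability under an external force [12]. To our knowledge, neither discrepancy in Theorem 1 has been narrowed.

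Here we close both, and we compute the limit of $L\gamma_L$. Our strategy has a parallel in the analysis of the $M/M/n$ queue by Gamarnik and Goldberg [6]. They view that queue as an infinite-server system joined to a single-server system. The single-server part has gap proportional to $(1-\sqrt\rho)^2$ at traffic intensity $\rho$, and a matching condition at the junction determines the limiting gap of the whole.

The polymer has a similar structure. Distant stretches relax in parallel. Within one stretch, the excursions can be removed by a single server with $\rho<1$. The limiting gap is then fixed by a matching condition at the points where a long excursion meets the pinned region. We share this two-part picture with [6], but use none of its theorems.

### 1.1. Outline of the paper

Section 2 contains the statements. Section 3 proves a Poincaré inequality for paths with bounded excursions, which already settles the conjecture. Sections 4–6 contain the asymptotic analysis, and Section 7 computes the limiting gap. Section 8 treats local observables. Section 9 compares our bounds with earlier ones, and Section 10 lists open questions. Two equilibrium lemmas are proved in the Appendix.

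## 2. Main results

### 2.1. Definitions and notation

Let $L=2n$. In the model *without wall*, $\Omega$ is the set of paths $\eta=(\eta_0,\dots,\eta_L)$ with steps $\pm1$ and $\eta_0=\eta_L=0$, and $\lambda_c=1$. In the model *with wall* we also require $\eta\ge0$, and $\lambda_c=2$. We treat both models together.

We often write paths as words in the letters $U$ (up) and $D$ (down). The *size* of a path is half its length. An *excursion* is the part of a path between consecutive zeros, and $r(\eta)$ is the number of excursions. The equilibrium measure is $\pi(\eta)\propto\lambda^{r(\eta)}$.

Let $\eta^x$ be obtained from $\eta$ by exchanging steps $x$ and $x+1$. If the result is not in $\Omega$, set $\eta^x=\eta$. The heat-bath dynamics performs this *flip* at rate
$$c_x(\eta)=\frac{\pi(\eta^x)}{\pi(\eta)+\pi(\eta^x)}.$$
The rates are bounded away from zero, and $c_x=1/2$ when $|\eta_x|\ge3$. We write $P_t$ for the semigroup, $\nabla_xf(\eta)=f(\eta^x)-f(\eta)$, and
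$$\mathcal E(f)=\frac12\sum_{x=1}^{L-1}\pi\big[c_x(\nabla_xf)^2\big],\qquad \gamma_L=\min_{f\text{ nonconstant}}\frac{\mathcal E(f)}{\operatorname{Var}_\pi f}.$$

Let $\Omega^\ell$ be the set of paths whose excursions all have size at most $\ell$, and let $\pi^\ell=\pi(\cdot\mid\Omega^\ell)$. Let $\mathcal E^\ell$ be the Dirichlet form, under $\pi^\ell$, of the dynamics in which flips that leave $\Omega^\ell$ are suppressed.

Set
$$\xi_x=|\eta_x|-|\eta_{x-1}|,\qquad \sigma_x=\tfrac12(\xi_x-\xi_{x+1}).$$
Thus $\sigma_x^2$ indicates a corner of $|\eta|$. The *profile* $h_L$ is the piecewise linear function with $h_L(x/L)=|\eta_x|/L$. It belongs to the compact space $\mathcal K$ of nonnegative 1-Lipschitz functions on $[0,1]$ that vanish at both ends. On $\mathcal K$ the uniform and $L^1$ topologies coincide. One flip changes $h_L$ by at most $2L^{-2}$ in $L^1$.

Constants $c,C>0$ may depend on $\lambda$ and on parameters declared fixed, but never on $L$ or $\ell$.

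### 2.2. The renewal structure

Put
$$\kappa=2\lambda/\lambda_c,\qquad d=\max(0,1-\lambda_c/\lambda),\qquad \varphi_0=\arcsin d.$$
In both models $|\eta|$ is a Dyck path with weight $\kappa^{r}$. The normalizing constant of $\pi$ is therefore $Z_n(\kappa)=\sum\kappa^r$, summed over Dyck paths of size $n$. For $\kappa>2$ define the increasing function
$$\Lambda(\kappa)=\frac{\kappa^2}{\kappa-1}=\frac4{1-d^2}.$$
We abbreviate $Z_n=Z_n(\kappa)$ and $\Lambda=\Lambda(\kappa)$. The next lemma is a form of the usual renewal description [8], and is proved in the Appendix.

**Lemma 1.** *Let $\lambda>\lambda_c$. There are $\theta\in(2/\kappa,1)$ and $\ell_0$ such that the following holds for $\ell_0\le\ell\le\infty$.*

*(i) Under $\pi^\ell$, the set $\{i:\eta_{2i}=0\}$ is a renewal process conditioned to contain $n$. The unconditioned process contains each integer with probability at least $1-\theta$, given its past.*

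*(ii) The $\pi^\ell$-probability that none of $k$ given even sites is a zero is at most $\theta^k/(1-\theta)$.*

*(iii) $(1-\theta)\Lambda^n\le Z_n\le\Lambda^n$.*

### 2.3. Main results

Our main theorem identifies the limiting gap.

**Theorem 2.** *In both models, and for every $\lambda>0$,*
$$\lim_{L\to\infty}L\gamma_L=\frac{\varphi_0^2}{2}=\begin{cases}0,&\lambda\le\lambda_c,\\[2pt] \frac12\arcsin^2(1-\lambda_c/\lambda),&\lambda>\lambda_c.\end{cases}$$

The proof also describes the slowest mode. For $0<\varphi<\pi/2$ let
$$H_\varphi(x)=\frac{\cos(\varphi(1-2x))-\cos\varphi}{2\varphi},\qquad 0\le x\le1.$$

**Corollary 1.** *Let $\lambda>\lambda_c$, and let $f_L$ be an eigenfunction for the gap with $\pi(f_L^2)=1$. Under the probability measure $f_L^2\pi$, the profile $h_L$ converges uniformly, in probability, to $H_{\varphi_0}$.*

We next state our bound on the distance to stationarity.

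**Theorem 3.** *Let $\lambda>\lambda_c$. There are $c>0$ and constants $C_m$ such that*
$$\operatorname{Var}_\pi(P_tf)\le C_m\exp(-c\sqrt t)$$
*for all $L$, all $t\ge0$, and all $f$ with $|f|\le1$ that depend on at most $m$ consecutive heights.*

Since the bound is uniform in $L$, it passes to the infinite-volume limit. By Theorem 1, the exponent $1/2$ cannot be improved.

Here is an interpretation of Theorem 2. Removing one $U$ and one $D$ from a stretch of slope $s$ divides the number of its configurations by about $4/(1-s^2)$. Handing the two steps to the pinned region multiplies the weight by about $\Lambda$. The junction therefore acts as a server with traffic intensity
$$\rho(s)=\frac{1-d^2}{1-s^2}.$$
A long excursion can persist only if $\rho(s)\ge1$ at both of its ends. Its slope must then turn from at least $d$ to at most $-d$, and the cheapest way to turn costs $\varphi_0^2/(2L)$.

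### 2.4. Outline of proof

We first show that the dynamics on $\Omega^\ell$ has gap at least $c/\ell$, whatever the value of $L$. Taking $\ell\approx\sqrt t$ gives Theorem 3. Taking $\ell$ to be a small multiple of $L$ shows that the slowest mode contains a macroscopic excursion. We then bound the Dirichlet form from below by a functional of the profile, prove the matching condition on the slope, and minimize. A tilted product measure gives the corresponding upper bound.

## 3. A Poincaré inequality on $\Omega^\ell$

The goal of this section is the following estimate.

**Theorem 4.** *Let $\lambda>\lambda_c$. There are $C$ and $\ell_1$ such that, for all $L$, all $\ell\ge\ell_1$ and all $f$,*
$$\operatorname{Var}_{\pi^\ell}f\le C\ell\,\mathcal E^\ell(f).$$
*In particular, $\gamma_L\ge c/L$.*

### 3.1. Decoupling distant stretches

We use a martingale decomposition, in the spirit of [13], together with a coupling of renewal processes. For $0\le i<j\le n$, let $A_{ij}=\{\eta_{2i}=\eta_{2j}=0\}$. On this event let $r_{ij}$ be the number of excursions in $[2i,2j]$.

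**Lemma 2.** *Let $\ell\ge\ell_0$. For each $i<j$, let $g_{ij}$ be any function of the path outside $(2i,2j)$. Then*
$$\operatorname{Var}_{\pi^\ell}f\le C\sum_{i<j}\pi^\ell\big[\mathbf 1_{A_{ij}}\,\theta^{r_{ij}}(f-g_{ij})^2\big].$$

*Proof.* Let $\mathcal F_i$ be generated by the excursions that start strictly before $2i$. Then
$$\operatorname{Var}f=\sum_{i=0}^{n-1}\mathbb E\operatorname{Var}\big(\mathbb E[f\mid\mathcal F_{i+1}]\,\big|\,\mathcal F_i\big).$$
The event $\{\eta_{2i}=0\}$ belongs to $\mathcal F_i$, and the $i$th conditional variance vanishes outside it.

On this event, let $\eta,\eta'$ be conditionally independent samples given $\mathcal F_i$. Let $2J$ be their first common zero after $2i$. Let $\eta''$ follow $\eta'$ up to $2J$ and $\eta$ afterwards.

Given $J$ and both paths up to $2J$, the two continuations are independent and identically distributed. Hence $(\eta,\eta'')$ is exchangeable. Moreover, given the two excursions starting at $2i$, each of $\eta,\eta''$ has the conditional law determined by its own excursion. These two excursions are independent. By Jensen's inequality, the conditional variance is at most
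$$\tfrac12\mathbb E\big[(f(\eta)-f(\eta''))^2\mid\mathcal F_i\big]\le2\,\mathbb E\big[(f(\eta)-g_{iJ}(\eta))^2\mid\mathcal F_i\big],$$
where we used $g_{iJ}(\eta)=g_{iJ}(\eta'')$.

Finally, $J=j$ requires that $\eta\in A_{ij}$ and that $\eta'$ avoid the $r_{ij}-1$ zeros of $\eta$ in $(2i,2j)$. Lemma 1(ii) gives $\mathbb P(J=j\mid\eta)\le C\mathbf 1_{A_{ij}}\theta^{r_{ij}}$. ∎

### 3.2. Serving one stretch

Luczak and Winkler [14] proved that uniformly random binary trees with $k-1$ and $k$ vertices can be coupled so that the first arises from the second by deleting a leaf. Encode a binary tree by the Dyck word $W=U\,W_{\rm left}\,D\,W_{\rm right}$. Deleting a leaf deletes a *peak*, that is, a factor $UD$. So there is a Markov kernel from Dyck paths of size $k$ to those of size $k-1$ that deletes a peak and maps the uniform law to the uniform law.

We define one *service* of a nonempty path as follows. If its first excursion has size one, delete that excursion. Otherwise the first excursion is $UWD$, or the reflection of such a word, and we apply the kernel to $W$. Let $\omega_k$ be the result of $k$ services applied to $\omega$.

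Put $\Lambda'=\Lambda(\kappa\theta)$. Since $2<\kappa\theta<\kappa$, we have $4<\Lambda'<\Lambda$.

**Lemma 3.** *For every path $\omega'$, possibly empty, and every $k\ge0$,*
$$\sum_\omega(\lambda\theta)^{r(\omega)}\,\mathbb P(\omega_k=\omega')\le C(\Lambda')^k(\lambda\theta)^{r(\omega')},$$
*where the sum is over paths whose size exceeds that of $\omega'$ by $k$.*

*Proof.* If $\omega'$ is empty, the sum is $Z_k(\kappa\theta)\le(\Lambda')^k$, by Lemma 1(iii) applied with $\kappa\theta$.

Otherwise, for some $v\le k$, the services delete whole excursions of total size $v$. They then shorten the next excursion by $k-v$, turning it into the first excursion of $\omega'$. The ratio of consecutive Catalan numbers is at most 4. So the probabilities of this last event, summed over the original excursion, total at most $4^{k-v}$. The left-hand side is therefore at most
$$(\lambda\theta)^{r(\omega')}\sum_{v\le k}(\Lambda')^v4^{k-v},$$
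and the claim follows from $\Lambda'>4$. ∎

### 3.3. Proof of Theorem 4

By Lemma 1(iii) we can fix an integer $T$ such that
$$\rho:=\Lambda'/Z_T^{1/T}<1.$$
Set $\ell_1=\max(\ell_0,T)$. Let $B_1,B_2,\dots$ be independent equilibrium paths of size $T$.

Given $i<j$ and $\eta\in A_{ij}\cap\Omega^\ell$, let $\omega$ be the part of $\eta$ in $[2i,2j]$. For $0\le k\le j-i$, let $\zeta_k$ be obtained from $\eta$ by replacing $\omega$ with
$$B_1\cdots B_{\lfloor k/T\rfloor}\,(UD)^{k\bmod T}\,\omega_k .$$
Then $\zeta_0=\eta$, and the law of $\zeta_{j-i}$ does not depend on $\omega$. We may thus take $g_{ij}=\mathbb Ef(\zeta_{j-i})$ in Lemma 2. By the Jensen and Cauchy–Schwarz inequalities,
$$(f(\eta)-g_{ij})^2\le\frac1{1-\sqrt\rho}\sum_{k<j-i}\rho^{-k/2}\,\mathbb E\big(f(\zeta_{k+1})-f(\zeta_k)\big)^2.\tag{1}$$

We next join $\zeta_k$ to $\zeta_{k+1}$ by flips. As in the canonical paths of Caraceni and Stauffer [4], we transport the peak that is to be deleted. Let $y=2(i+k)$ be the starting point of $\omega_k$.

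(a) Move the peak leftwards until it occupies $[y,y+2]$. Each move is $UUD\to UDU$ or $DUD\to UDD$, and is a single flip. For a negative excursion, use the reflected moves.

(b) If the pair on $[y,y+2]$ is $DU$, flip it to $UD$. If $T$ divides $k+1$, turn the block $(UD)^T$ ending at $y+2$ into $B_{(k+1)/T}$, using a bounded number of flips inside that block.

This takes at most $C\ell$ flips and stays in $\Omega^\ell$. Let $N_k(\zeta,x)$ be the number of times it flips the path $\zeta$ at $x$. We claim that
$$\sum_{i<j}\ \sum_{\eta\in A_{ij}\cap\Omega^\ell}\theta^{r_{ij}}\lambda^{r(\eta)}\,\mathbb EN_k(\zeta,x)\le C\rho^k\lambda^{r(\zeta)},\tag{2}$$
where only pairs with $j-i>k$ contribute.

Fix $\zeta,x,k$. In phase (a), $y$ is the last zero of $\zeta$ before $x$, and the moving peak is adjacent to $x$. In phase (b), $|y-x|\le2T+2$. So there are boundedly many possibilities for the phase, for $y$ (hence for $i$), and for the position of the peak.

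Fix one of these, and fix $r=r(\omega_{k+1})\ge0$. We can then read off from $\zeta$ the endpoint $j$, the path $\omega_{k+1}$, the blocks $B_1,\dots,B_{\lfloor k/T\rfloor}$, and the part of $\eta$ outside $(2i,2j)$. Together these pieces have $r(\zeta)+O(1)$ excursions. A block $B$ has probability $\lambda^{r(B)}/Z_T$, and Lemma 3 bounds the sum over $\omega$. The contribution to (2) is thus at most
$$C(\Lambda')^{k+1}Z_T^{-\lfloor k/T\rfloor}\theta^r\lambda^{r(\zeta)}\le C\rho^k\theta^r\lambda^{r(\zeta)}.$$
Summing over $r$ proves (2).

Now apply Cauchy–Schwarz along each sequence of flips, and combine Lemma 2 with (1) and (2). This gives
$$\operatorname{Var}_{\pi^\ell}f\le\frac{C\ell}{1-\sqrt\rho}\sum_{k\ge0}\rho^{k/2}\,\mathcal E^\ell(f)=\frac{C\ell}{(1-\sqrt\rho)^2}\,\mathcal E^\ell(f).$$
The bound on $\gamma_L$ follows by taking $\ell=\max(n,\ell_1)$. ∎

The last denominator is the spectral gap of the $M/M/1$ queue with service rate 1 and arrival rate $\rho$.

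## 4. An upper bound on $\gamma_L$

In this section $\lambda>0$ is arbitrary, and we prove one half of Theorem 2.

**Proposition 1.** $\limsup_{L\to\infty}L\gamma_L\le\varphi_0^2/2$.

Fix $\varphi\in(\varphi_0,\pi/2)$, and define
$$s(x)=H_\varphi'(x)=\sin(\varphi(1-2x)),\qquad a=\operatorname{artanh}s,\qquad g(\eta)=\exp\Big(\frac12\sum_{x=1}^La(x/L)\,\xi_x\Big).$$
Because $s(0)>d$, the tilt $g^2$ makes the profile $H_\varphi$ locally stable. A similar effect occurs for a constant force in [12]. The precise statement, proved in the Appendix, is as follows.

**Lemma 4.** *Let $\mathcal N$ be a sufficiently small open neighborhood of $H_\varphi$. Then $\pi(h_L\in\mathcal N)\to0$. Under the probability measure proportional to $g^2\mathbf 1\{h_L\in\mathcal N\}\pi$, we have, in probability,*
$$h_L\to H_\varphi,\qquad\frac1L\sum_xa'(x/L)^2\sigma_x^2\to2\varphi^2.$$

*Proof of Proposition 1.* Choose $\chi:\mathcal K\to[0,1]$ that is Lipschitz for the $L^1$ norm, equals 1 near $H_\varphi$, and has compact support in $\mathcal N$. Let $f=\chi(h_L)g$ and $M=\pi[g^2;h_L\in\mathcal N]$. By Cauchy–Schwarz and Lemma 4,
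$$\operatorname{Var}_\pi f\ge\big(1-\pi(h_L\in\mathcal N)\big)\pi(f^2)=(1-o(1))M.$$

Write $\nabla_xf=\chi\nabla_xg+g(\eta^x)\nabla_x\chi$. Since $|\nabla_x\chi|\le CL^{-2}$, the second term alone contributes $O(L^{-3})M$ to the Dirichlet form. For the first term,
$$(\nabla_xg)^2\le L^{-2}\big(a'(x/L)^2+o(1)\big)\sigma_x^2g^2.$$
Under the tilted measure $h_L\to H_\varphi$, so the fraction of sites with $c_x\ne1/2$ tends to zero in probability. By Lemma 4, the first term alone contributes at most $(2\varphi^2+o(1))M/(4L)$. The cross term is negligible by Cauchy–Schwarz.

Hence $\limsup L\gamma_L\le\varphi^2/2$. Let $\varphi\downarrow\varphi_0$. ∎

## 5. Asymptotic analysis of the Dirichlet form

We now bound $L\mathcal E(f)$ from below in terms of the profile. For $h\in\mathcal K$ define
$$J_G(h)=\frac12\int G'h'-\frac12\int G^2(1-h'^2),\qquad \mathcal I(h)=\sup_{G\in C_c^1(\{h>0\})}J_G(h)\ \ge0.$$
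Convergence in $\mathcal K$ implies weak $L^2$ convergence of derivatives, so $J_G$ is lower semicontinuous. The condition $\operatorname{supp}G\subset\{h>0\}$ is open in $h$, so $\mathcal I$ is lower semicontinuous as well.

**Proposition 2.** *Suppose that $\pi(f_L^2)=1$ and that, along a subsequence, the law of $h_L$ under $f_L^2\pi$ converges to $\nu$. Then, along that subsequence,*
$$\liminf L\mathcal E(f_L)\ge\int\mathcal I\,d\nu.$$

We first prove a local version. It adapts the energy estimate and the one-block estimate from the theory of hydrodynamic limits [10].

**Lemma 5.** *Let $h_0\in\mathcal K$ and $b<\mathcal I(h_0)$. There is a neighborhood $\mathcal N$ of $h_0$ such that, for all large $L$, every $f$ vanishing outside $\{h_L\in\mathcal N\}$ satisfies $L\mathcal E(f)\ge b\,\pi(f^2)$.*

*Proof.* Choose $G$, $\delta>0$ and a ball around $h_0$ such that every $h$ in the ball has $J_G(h)\ge b+\delta$, and $h\ge\delta$ on a fixed neighborhood of $\operatorname{supp}G$. Let $\mathcal N$ be the concentric ball of half the radius. We may assume that $\pi(f^2)=1$ and $L\mathcal E(f)\le b$.

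Put $G_x=G(x/L)$. If $G_x\ne0$, then every flip at $x$ that involves the support of $f$ has rate $1/2$, preserves $\pi$, and reverses $\sigma_x$. Therefore
$$\frac{G_x}L\pi[f^2\sigma_x]=\frac{G_x}{2L}\pi\big[(f(\eta)^2-f(\eta^x)^2)\sigma_x\big]\le\frac14\pi\big[(\nabla_xf)^2\big]+\frac{G_x^2}{L^2}\pi[f^2\sigma_x^2].$$
Summation by parts gives $\sum_xG_x\sigma_x=\frac12\int G'h_L'$. Hence
$$L\mathcal E(f)\ge\pi\Big[f^2\Big(\frac12\int G'h_L'-\frac1L\sum_xG_x^2\sigma_x^2\Big)\Big].\tag{3}$$

Fix $m\ge2$ and divide the steps into consecutive blocks of $m$, the last possibly shorter. Consider a block on which $G$ does not vanish identically. Let $\Pi$ be conditional expectation given the heights outside its interior.

On a fiber of $\Pi$ where $f$ is not identically zero, the block lies far from height zero. The conditional law is then uniform over the orderings of its steps. If $\bar\xi$ is the average of $\xi$ over the block, then at each interior site
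$$\Pi\sigma_x^2=\frac m{m-1}\cdot\frac{1-\bar\xi^2}2.$$
Flips connect the fiber, which has at most $2^m$ elements. So $\pi[(f-\Pi f)^2]\le C_m\mathcal E(f)$, and
$$\big|\pi[f^2(\sigma_x^2-\Pi\sigma_x^2)]\big|\le\pi\big|f^2-(\Pi f)^2\big|\le2\sqrt{C_m\mathcal E(f)}=o(1).$$

Let $\tilde h$ interpolate $h_L$ linearly between the endpoints of the blocks. Then $\|\tilde h-h_L\|_\infty\le m/L$ and $\int G'(\tilde h'-h_L')=o(1)$. Thus (3) yields
$$L\mathcal E(f)\ge\pi[f^2J_G(\tilde h)]-C/m-o(1)\ge b+\delta-C/m-o(1),$$
with errors uniform in $f$. Choosing $m$ large finishes the proof. ∎

*Proof of Proposition 2.* Let $\psi$ be continuous on $\mathcal K$, with $\psi<\mathcal I$ pointwise. By compactness, $\mathcal K$ is covered by finitely many open sets $\mathcal N_i$ as in Lemma 5, with constants $b_i\ge\sup_{\mathcal N_i}\psi$. Choose $L^1$-Lipschitz functions $\chi_i$ that vanish outside $\mathcal N_i$ and satisfy $\sum_i\chi_i^2=1$.

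We use the IMS localization identity (see [5]), which here reads
$$\sum_i\big(\nabla_x(\chi_if)\big)^2=(\nabla_xf)^2+f(\eta)f(\eta^x)\sum_i(\nabla_x\chi_i)^2.$$
Since $|\nabla_x\chi_i|\le CL^{-2}$, it gives
$$L\mathcal E(f_L)+O(L^{-2})\ge\sum_iL\mathcal E(\chi_if_L)\ge\sum_ib_i\,\pi(\chi_i^2f_L^2)\ge\pi[f_L^2\psi(h_L)].$$
Hence $\liminf L\mathcal E(f_L)\ge\int\psi\,d\nu$. Being nonnegative and lower semicontinuous, $\mathcal I$ is an increasing limit of such functions $\psi$. Monotone convergence completes the proof. ∎

We will also need to know what finiteness of $\mathcal I$ implies.

**Lemma 6.** *Let $\mathcal I(h)<\infty$. Then $\arcsin h'$ is absolutely continuous on each component of $\{h>0\}$, up to its endpoints, and*
$$\int_{\{h>0\}}\big((\arcsin h')'\big)^2\le8\,\mathcal I(h).\tag{4}$$
*At every zero $u<1$ of $h$, the right derivative $h'(u+)$ exists. It vanishes unless $u$ is the left endpoint of a component. The symmetric statement holds for left derivatives.*

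*Proof.* Optimizing over scalar multiples of $G$ gives
$$\Big(\int G'h'\Big)^2\le8\,\mathcal I(h)\int G^2(1-h'^2).$$
By the Riesz representation theorem, $h''=w\sqrt{1-h'^2}$ on $\{h>0\}$ in the sense of distributions, where $\int w^2\le8\mathcal I(h)$. For $0<\tau<1$, the derivative of $\arcsin(\tau h')$ is bounded in absolute value by $|w|$. Letting $\tau\uparrow1$ proves absolute continuity and (4).

On each component, $h'$ vanishes at a maximum of $h$. So on a component of length $l$ we have $|h'|\le\sqrt{8\mathcal I(h)\,l}$. If $u$ is the left endpoint of a component, then $h'(u+)$ exists by continuity of $h'$. Otherwise zeros of $h$ accumulate at $u$ from the right. The components there have lengths tending to zero, and so $h'(u+)=0$. ∎

## 6. The slope at the junction

In this section $\lambda>\lambda_c$, and we prove the matching condition.

Let $[u_L,v_L]$ be the interval of the longest excursion, taking the leftmost in case of a tie. Fix $\alpha,\delta>0$. For $0<\varepsilon<\alpha/4$ put $m=\lfloor\varepsilon L\rfloor$. When $v_L-u_L\ge\alpha L$, call the first $m$ steps of this excursion its *first window*, and the next $m$ its *second window*. Let $p$ be the fraction of steps with $\xi=-1$ in the first window. Let $q$ be the fraction with $\xi=+1$ in the second. Define
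$$\mathcal B_\varepsilon=\{v_L-u_L\ge\alpha L,\ \ pq\ge(1+\delta)/\Lambda\}.$$

**Proposition 3.** *If $\pi(f_L^2)=1$ and $\mathcal E(f_L)=O(1/L)$, then*
$$\lim_{\varepsilon\downarrow0}\limsup_{L\to\infty}\pi[f_L^2;\mathcal B_\varepsilon]=0.$$

*Proof.* Fix an integer $T$. We associate a random path $\eta'$ with each $\eta\in\mathcal B_\varepsilon$. We describe the construction for a positive excursion; for a negative one, reflect it.

Mark $T$ uniformly chosen down steps in the first window and $T$ uniformly chosen up steps in the second. This is possible for large $L$, because $p,q\ge1/\Lambda$. Delete the marked steps, and insert at $u_L$ an independent equilibrium path $B$ of size $T$. The deleted down steps precede the deleted up steps, so no remaining point is lowered. Thus $\eta'$ has an excursion on $[u_L+2T,v_L]$, and $r(\eta')=r(\eta)+r(B)$.

*The density of $\eta'$.* Given $\eta'$, there are at most $2/\alpha$ possible values of $u_L$. Each of them determines $B$, $p$ and $q$. The original positions of the marks then determine $\eta$. By Lemma 1(iii), for large $L$,
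$$\sum_{\eta\in\mathcal B_\varepsilon}\pi(\eta)\,\mathbb P(\eta\to\eta')\le\frac{2\pi(\eta')}{\alpha Z_T}\max_{p,q}\frac{\binom mT^2}{\binom{pm}T\binom{qm}T}\le\frac{C}{\alpha(1+\delta)^T}\,\pi(\eta').\tag{5}$$
Here the maximum is over $pq\ge(1+\delta)/\Lambda$, and $C$ does not depend on $T$.

*The cost of reaching $\eta'$.* Move the marked up steps to $u_L$ by adjacent transpositions, one at a time, starting with the leftmost. Then move the marked down steps in the same way, so that they follow directly. This creates the word $U^TD^T$ at $u_L$. Turn it into $B$ by flips inside the block.

The first stage only raises the path. The second only lowers it, and ends at a path whose only new zero is $u_L+2T$. Hence every intermediate path $\zeta$ lies in $\Omega$ and satisfies $\pi(\eta)\le C_T\pi(\zeta)$. There are at most $C_Tm$ flips.

Consider a given flip $(\zeta,x)$. One of $u_L$ and $u_L+2T$ starts an excursion of $\zeta$ of length at least $\alpha L-2T$. So there are at most $C_{T,\alpha}$ possibilities for $u_L$, for $B$, and for the index of the mark being moved (or of the flip inside the block). Given these, the original positions of the marks determine $\eta$. There are at most $m^{2T}$ choices of positions, and each marking has probability at most $C_Tm^{-2T}$.

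The total $\pi$-mass passing through $(\zeta,x)$ is therefore at most $C_{T,\alpha}\pi(\zeta)$. By Cauchy–Schwarz,
$$\pi\big[\mathbf 1_{\mathcal B_\varepsilon}\,\mathbb E(f_L(\eta)-f_L(\eta'))^2\big]\le C_{T,\alpha}\,m\,\mathcal E(f_L).\tag{6}$$

Combining (5) and (6),
$$\pi[f_L^2;\mathcal B_\varepsilon]\le C_{T,\alpha}\,\varepsilon L\mathcal E(f_L)+\frac{C}{\alpha(1+\delta)^T}.$$
Let $L\to\infty$, then $\varepsilon\downarrow0$, and then $T\to\infty$. ∎

## 7. The limiting spectral gap and the slowest mode

We can now assemble the results of Sections 3–6.

*Proof of Theorem 2 and Corollary 1.* For $\lambda\le\lambda_c$, Proposition 1 suffices. Let $\lambda>\lambda_c$, and let $f_L$ be a normalized eigenfunction for the gap. Then $\pi(f_L)=0$, and $\mathcal E(f_L)=\gamma_L=O(1/L)$ by Proposition 1.

*A macroscopic excursion.* Let $\alpha>0$ and $\ell=\lceil\alpha L\rceil$. By Lemma 1(ii), $\pi(\Omega\setminus\Omega^\ell)\le CL\theta^\ell\to0$. Since $\pi(f_L)=0$, Cauchy–Schwarz gives $\pi^\ell(f_L)\to0$. Theorem 4 now implies
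$$\pi[f_L^2;\Omega^\ell]\le C\ell\,\mathcal E(f_L)+o(1)\le C\alpha+o(1),\tag{7}$$
with $C$ independent of $\alpha$.

Take any subsequence along which $(h_L,u_L/L,v_L/L)$ converges in law under $f_L^2\pi$, and call the limit $(h,u,v)$. Almost surely $h(u)=h(v)=0$, and $u<v$ by (7). Propositions 1 and 2 give, along this subsequence,
$$\mathbb E\,\mathcal I(h)\le\liminf L\gamma_L\le\limsup L\gamma_L\le\varphi_0^2/2.\tag{8}$$
In particular, Lemma 6 applies almost surely.

*The slopes at its ends.* On $\{v-u>\alpha\}$ define
$$s_1=\frac{h(u+\varepsilon)}\varepsilon,\qquad s_2=\frac{h(u+2\varepsilon)-h(u+\varepsilon)}\varepsilon.$$
The quantities $(1-s_1)/2$ and $(1+s_2)/2$ are the limits of $p$ and $q$. Recall that $4/\Lambda=1-d^2$. By Proposition 3 and the portmanteau theorem,
$$\lim_{\varepsilon\downarrow0}\mathbb P\big(v-u>\alpha,\ (1-s_1)(1+s_2)>(1+2\delta)(1-d^2)\big)=0.$$
As $\varepsilon\downarrow0$, both $s_1$ and $s_2$ tend to $h'(u+)\ge0$. Since $\alpha$ and $\delta$ are arbitrary, $1-h'(u+)^2\le1-d^2$ almost surely. That is, $h'(u+)\ge d$.

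The proof of Proposition 3 applies equally at the right end of the same excursion. It gives $h'(v-)\le-d$.

*Minimization.* By Lemma 6, $u$ is the left endpoint of a component of $\{h>0\}$, and $v$ is the right endpoint of a component. Let $y_1\le y_2$ be maximum points of $h$ in these components, with $y_1=y_2$ if the components coincide. The function $\arcsin h'$ changes by at least $\varphi_0$ on each of $[u,y_1]$ and $[y_2,v]$. By (4) and Cauchy–Schwarz,
$$8\,\mathcal I(h)\ge\frac{\varphi_0^2}{y_1-u}+\frac{\varphi_0^2}{v-y_2}\ge4\varphi_0^2.\tag{9}$$
So equality holds throughout (8). By compactness, every subsequence has a further subsequence of the kind considered. This proves Theorem 2.

Equality must also hold almost surely in (9). This forces $u=0$, $v=1$ and $y_1=y_2=1/2$. It also forces $\arcsin h'$ to be affine on each half of $[0,1]$, with values $\varphi_0,0,-\varphi_0$ at $0,\frac12,1$. Hence $h=H_{\varphi_0}$, which proves Corollary 1. ∎

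## 8. Bounds on the distance to stationarity

Here we use the fact that the constant in Theorem 4 does not depend on $L$.

*Proof of Theorem 3.* Let $\eta(t)$ be the stationary process. By reversibility,
$$\operatorname{Var}_\pi(P_{t/2}f)=\mathbb E\big[f(\eta(0))f(\eta(t))\big]-\pi(f)^2.$$
We may assume that $t$ is large and $t\ge m$. Let $S$ be the interval on which $f$ depends. Let $S_1$ and $S_2$ be the sets of sites of $[0,L]$ within distance $10t$ and $20t$ of $S$.

Let $V$ be the interval between the first and last zeros of $\eta(0)$ in $S_2$. By Lemma 1(ii), $V$ exists and contains $S_1$, except with probability $Ce^{-ct}$. Given such a $V$ and the path outside it, the path on $V$ has the equilibrium law $\pi_V$ of that interval.

First, freeze all heights outside the interior of $V$, keeping the same rate-one update clocks inside. A discrepancy can reach $S$ by time $t$ only through a chain of at least $10t-2$ successive rings at neighboring sites. This has probability at most $Ce^{-ct}$.

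Second, let $\ell=\lceil\sqrt t\rceil$. The interval $V$ has at most $Ct$ sites. By stationarity and Lemma 1(ii), the dynamics on $V$ contains an excursion of size greater than $\ell$ at some time in $[0,t]$ with probability at most $Ct^3\theta^\ell$. Up to an error of that order, it can be coupled to agree with the stationary restricted dynamics. By Theorem 4, the dynamics on $V$ therefore satisfies
$$\mathbb E\big[f(\eta(0))f(\eta(t))\big]\le\pi_V(f)^2+e^{-t/(C\ell)}+Ct^3\theta^\ell.$$

Finally, take independent samples from $\pi_V$ and $\pi$. Two independent unconditioned renewal processes both contain a given integer with probability at least $(1-\theta)^2$, given their past. By Lemma 1(i), the two samples have a common zero in $S_1$ on each side of $S$, except with probability $Ce^{-ct}$. (If $S_1$ reaches an end of $[0,L]$, that end is such a zero.) Exchanging the samples between their outermost common zeros in $S_1$ preserves their joint law. Hence $|\pi_V(f)-\pi(f)|\le Ce^{-ct}$.

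Adding these estimates proves the theorem. ∎

## 9. Comparison with earlier bounds

The lower bound on the gap in [3] extends the monotone coupling method of [15]. It has the order $L^{-2}$ of the unpinned dynamics, and so does not detect localization. Theorem 4 gains a full factor of $L$, because it compares the growth rate 4 of a long excursion with the larger growth rate $\Lambda$ of the pinned region. It makes no use of monotonicity. Theorem 2 shows that the upper bound of [3] has the right order, and supplies the constant.

The bound $\gamma_L\ge c/L$ would not be enough for the argument of Section 8. Finite speed of propagation only reduces the system to length of order $t$, where that bound gives no decay by time $t$. The argument needs the stronger fact that the relaxation time is controlled by the longest permitted excursion.

A birth–death model for the size of a single Ising droplet, with gap of order $L^{-1}$, was studied in [1]. Section 3 carries out a reduction of this kind for the full polymer dynamics, with arbitrarily many excursions of arbitrary shape.

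## 10. Conclusion and open questions

We have shown that the relaxation time of the localized polymer is asymptotic to $2L/\arcsin^2(1-\lambda_c/\lambda)$, with or without a wall. We have also identified the shape of its slowest mode, and shown that local observables relax with stretching exponent $1/2$.

Several questions remain. Our constants degenerate as $\lambda\downarrow\lambda_c$. In the window $\lambda-\lambda_c\asymp L^{-1/2}$, the formula of Theorem 2 becomes comparable to the unpinned gap, and one would like to find the limit of $L^2\gamma_L$ there. This window is the analogue of the Halfin–Whitt regime of [6]. We also do not know whether $t^{-1/2}\log\operatorname{Var}(P_tf)$ converges in infinite volume. Finally, Section 3 relies on the combinatorics of Dyck paths, and more general step distributions would require a substitute for the kernel of [14].

## Appendix

*Proof of Lemma 1.* Let $\mathrm{Cat}(k)$ be the $k$th Catalan number. The excursions of size $k$ have total weight $\kappa\,\mathrm{Cat}(k-1)$, and
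$$\sum_{k\ge1}\kappa\,\mathrm{Cat}(k-1)z^k=\frac\kappa2\big(1-\sqrt{1-4z}\big).$$
This equals 1 at $z=1/\Lambda$. Define $\Lambda_\ell$ by requiring that
$$K_\ell(k)=\kappa\,\mathrm{Cat}(k-1)\,\Lambda_\ell^{-k}\,\mathbf 1\{k\le\ell\}$$
be a probability distribution. Then $\Lambda_\ell\uparrow\Lambda>4$. Choose $\ell_0$ with $\Lambda_{\ell_0}>4$, and choose $\theta<1$ larger than both $4/\Lambda_{\ell_0}$ and $2/\kappa$.

Under $\pi^\ell$, the set $\{i:\eta_{2i}=0\}$ is the $K_\ell$-renewal process conditioned to contain $n$. Since $K_\ell(k+1)\le\theta K_\ell(k)$, the hazard rate of $K_\ell$ is at least $1-\theta$. This proves (i).

The conditioning event has probability at least $1-\theta$, which gives (ii). For $\ell=\infty$ that probability equals $Z_n\Lambda^{-n}$, which gives (iii). ∎

*Proof of Lemma 4.* Both claims concern $|\eta|$, so we may work with Dyck paths weighted by $\kappa^r$. Given a small $\delta>0$, take $\mathcal N$ so small that its members are positive on $[\delta,1-\delta]$ and exceed $H_\varphi(1/2)/2$ at $1/2$.

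By Hoeffding's inequality, at most $2^Le^{-cL}$ paths have profile in $\mathcal N$, where $c$ does not depend on $\delta$. Each has at most $\delta L+1$ excursions. Also $Z_n\ge\kappa\,\mathrm{Cat}(n-1)=2^Le^{-o(L)}$. For small $\delta$, it follows that $\pi(h_L\in\mathcal N)\to0$.

Let $Q$ be the law of the walk from 0 with independent $\pm1$ steps of means $s(x/L)$. Let $A$ be the event that this walk is a Dyck path with profile in $\mathcal N$. The tilted measure is proportional to $\kappa^r\mathbf 1_AQ$. We prove two estimates for it.

First, for some $\beta>1$,
$$Q[\kappa^{\beta r};A]\le C.\tag{10}$$
Since $\varphi>\varphi_0$, we can choose $\kappa_1>\max(\kappa,2)$ with $\Lambda(\kappa_1)<4/\cos^2\varphi$. Choose $\beta>1$ with $\kappa^\beta\le\kappa_1$.

A path in $A$ consists of an initial Dyck path, one long excursion, and a final Dyck path. The two outer parts have length at most $\delta L$. A given Dyck word of size $k$ occurs in either outer position with $Q$-probability at most $(\frac14\cos^2\varphi+C\delta)^k$. By independence and Lemma 1(iii), the left-hand side of (10) is at most
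$$\kappa_1\Big(\sum_{k\ge0}\Lambda(\kappa_1)^k\big(\tfrac14\cos^2\varphi+C\delta\big)^k\Big)^2.$$
This is finite for small $\delta$.

Second,
$$Q[\kappa^r;A]\ge e^{-o(L)}.\tag{11}$$
Let $k=\lceil L^{3/4}\rceil$. Require the first $k$ steps to go up. Then require the walk to stay within $L^{2/3}$ of its conditional mean until time $L-2k$, an event whose probability tends to one. The walk is then positive up to that time, and its height there is $(1+\sin\varphi+o(1))k<2k$. So it can be completed by $2k$ prescribed steps that first reach zero at time $L$. The resulting paths have $r=1$, lie in $A$ for large $L$, and have total probability at least $e^{-Ck}$. This proves (11).

By (10), (11) and Hölder's inequality, any event of $Q$-probability at most $e^{-cL}$ has vanishing probability under the tilted measure. Under $Q$, the bounded differences inequality gives such a bound for any fixed deviation of the rescaled walk from $H_\varphi$. It does the same for any fixed deviation of the walk's weighted corner count $L^{-1}\sum_xa'(x/L)^2\sigma_x^2$ from
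$$\frac12\int_0^1a'^2(1-s^2)=\frac12\int_0^1\frac{s'^2}{1-s^2}=2\varphi^2.$$
This completes the proof. ∎
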